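\documentclass{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\cc}{{\mathcal C}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\co}{{\mathcal O}}
\newcommand{\cu}{{\mathcal U}}
\newcommand{\cv}{{\mathcal V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\perf}{\mathsf{perf}}
\newcommand{\Pic}{\mathbf{Pic}}
\newcommand{\Ab}{\mathsf{Ab}}
\newcommand{\NChow}{\mathsf{NChow}}
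\newcommand{\NHom}{\mathsf{NHom}}
\newcommand{\NNum}{\mathsf{NNum}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Picard varieties of dg categories]{Topological periodic cyclic homology and Picard varieties of differential graded categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ca$ be a smooth and proper differential graded (dg) category over a field of characteristic zero. A family of objects of $\ca$ over a projective curve $C$ induces a map from $H^1_{dR}(C)$ to the periodic cyclic homology of $\ca$. Using topological periodic cyclic homology at almost all primes, we prove that its kernel comes from an abelian subvariety of the Jacobian of $C$.

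We deduce that $\ca$ has a Picard variety, whose de Rham homology is the whole part of $HP_1(\ca)$ generated by curves. An abelian variety with this property was previously available only under a noncommutative standard conjecture.

Finally, over $\C$, we show that the Chern characters of the topological $K$-theory classes carried by curves form a rational structure on their complex span, as the lattice conjecture predicts.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Topological Hochschild and cyclic homology were extended to dg categories in \cite{Tabuada}, with the aim of extracting information about the $K$-theory of noncommutative spaces from their trace invariants. A central open problem of this kind is the {\em lattice conjecture}. Let $\ca$ be a smooth and proper dg category over $\C$. Its periodic cyclic homology $HP_\ast(\ca)$ plays the role of de Rham cohomology, and Katzarkov, Kontsevich and Pantev \cite{KKP} predicted that it carries a rational structure; see also \cite{Kaledin}. Blanc \cite{Blanc} constructed a topological $K$-theory with a Chern character
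$$ Ch^{top}: K^{top}_\ast(\ca) \longrightarrow HP_\ast(\ca)\,,$$
and the conjecture asserts that this map becomes bijective after complexification. It is known for admissible subcategories of smooth projective varieties \cite{Blanc}, for proper connective dg algebras \cite{Konovalov} and for many stacks \cite{HLP} \cite{Khan}. These proofs ultimately reduce to the topology of commutative spaces. For an arbitrary $\ca$ there are $p$-adic comparison theorems \cite{PV} \cite{Matsumoto} \cite{Periods}, but they do not address the Betti rational structure.

The difficulty is already present for a dg functor $\Phi: \perf(C) \rightarrow \ca$, with $C$ a smooth projective curve. The conjecture forces the kernel of $H^1(C,\C) \rightarrow HP_1(\ca)$ to be defined over $\Q$. Nothing in the definition of $HP$ prevents it from being an irrational subspace, in which case a torus would be wound densely into a smaller space. Our main theorem shows that this never happens.

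\begin{theorem}[see theorem~\ref{main}]\label{M1}
Let $k$ be a field of characteristic zero, $\ca$ a smooth and proper dg category over $k$, $C$ a smooth projective curve and $\Phi:\perf(C) \rightarrow \ca$ a Morita morphism. Then the kernel of
$$HP_1(\Phi): H^1_{dR}(C) \longrightarrow HP_1(\ca)$$
is the de Rham homology of an abelian subvariety of the Jacobian of $C$.
\end{theorem}

Let $HP_1^{curv}(\ca)$ be the sum of the images of all these maps. Marcolli and Tabuada \cite{MT} asked whether the theory of intermediate Jacobians extends to noncommutative spaces. Using numerical motives, they attached to $\ca$ an abelian variety $\mathbf{J}(\ca)$ whose de Rham realization embeds in $HP_1^{curv}(\ca)$. They obtained equality \cite[1.3]{MT} assuming that homological and numerical equivalence agree on $\perf(C)\otimes \ca$ for every curve $C$. Theorem~\ref{M1} gives an abelian variety for which equality holds with no assumption.

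\begin{theorem}[see theorems~\ref{picard} and \ref{hodge}]\label{M2}
Over a field of characteristic zero, every smooth and proper dg category $\ca$ has a {\em Picard variety} $\Pic(\ca)$. It is an abelian variety up to isogeny, functorial in $\ca$ and additive on semi-orthogonal decompositions, with natural maps
$$ H_1^{dR}(\Pic(\ca)) \stackrel{\sim}{\longrightarrow} HP_1^{curv}(\ca)\,, \qquad \Lie \Pic(\ca) \hookrightarrow HH_{-1}(\ca)\,.$$
The variety $\mathbf{J}(\ca)$ is a quotient of $\Pic(\ca)$.
\end{theorem}

Now let $k=\C$, and let $\Lambda(\ca) \subseteq HP_1(\ca)$ be the $\Q$-span of the Chern characters of the classes of $K_1^{top}(\ca)$ which come from smooth projective curves. Infinitely many curves contribute, and it is not clear from the definition that $\Lambda(\ca)$ has finite dimension.

\begin{theorem}[see theorem~\ref{lattice}]\label{M3}
For every smooth and proper dg category $\ca$ over $\C$, the map $\Lambda(\ca)\otimes_{\Q}\C \rightarrow HP_1(\ca)$ is injective, with image $HP_1^{curv}(\ca)$. Moreover $\Lambda(\ca) \simeq H_1(\Pic(\ca),\Q)$ is a polarizable Hodge structure.
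\end{theorem}

These results fall short of the lattice conjecture. We do not prove that $Ch^{top}$ is surjective, we do not determine its kernel, and we say nothing about classes which need parameter spaces of higher dimension. What we prove is the rationality that the conjecture predicts for the classes of projective curves, for every smooth and proper dg category.

The proof of theorem~\ref{M1} is arithmetic. The cyclotomic Frobenius on $TP$ commutes with every dg functor in characteristic $p$. Combining this with a theorem of Petrov and Vologodsky \cite{PV}, we show in section~\ref{secTP} that the kernel is stable under the usual crystalline Frobenius of $C$ at almost all primes. Over a number field, such subspaces are algebraic. This rests on Bost's algebraicity theorem \cite{Bost}, applied to a universal vector extension as in Andr{\'e} \cite[7.4]{Andre}, Andreatta, Barbieri-Viale and Bertapelle \cite{ABB} and Tang \cite{Tang}; the point of view goes back to Ogus \cite{Ogus}. We give the argument in appendix~\ref{appendix}. In section~\ref{secmain} we pass from number fields to arbitrary fields by parallel transport. The statement about Hochschild homology uses Mathew's method of lifting to the sphere spectrum \cite{Mathew}.

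\section{Preliminaries}
{\bf Throughout the article $k$ is a field of characteristic zero, and tensor products of dg categories are derived.}

\begin{notation}
A {\em morphism} of dg categories over a ring $R$ is a morphism in the Morita homotopy category. If $\ca$ and $\cb$ are smooth and proper, morphisms $\cb \rightarrow \ca$ correspond to perfect modules over $\cb^{op}\otimes_R \ca$. In particular, every class of $K_0(\cb^{op}\otimes_R\ca)$ is the class of a morphism. We write $HP(\ca/R)=HH(\ca/R)^{tS^1}$, and we omit the base when it is $k$.
\end{notation}

A {\em curve} over $R$ is a smooth $R$-scheme of relative dimension one, not necessarily connected. For an affine or projective curve $Y$ we have a natural isomorphism
\begin{equation}\label{HKR}
HP_1(\perf(Y)/R) \simeq H^1_{dR}(Y/R)\,.
\end{equation}
Indeed, $HP$ has a filtration whose graded pieces are the shifts $R\Gamma_{dR}(Y/R)[2i]$, and de Rham cohomology lies in degrees $0$, $1$ and $2$; see \cite{Antieau}. The same holds after $p$-completion for formal curves over $\Z_p$, see \cite[1.17]{BMS}.

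\begin{notation}
We write $H(B)=H_1^{dR}(B/k)$ for the first de Rham homology of an abelian variety $B$. For a projective curve $C$ over $k$, we denote by $J(C)=\mathrm{Pic}^0(C)$ its Jacobian. The dual of $J(C)$ is the Albanese variety, so that
$$H^1_{dR}(C)=H^1_{dR}(J(C)^{\vee})=H(J(C))\,.$$
\end{notation}

\begin{definition}\label{algebraic}
A subspace of $H(B)$ is {\em algebraic} if it equals $H(B_0)$ for an abelian subvariety $B_0\subseteq B$ defined over $k$.
\end{definition}
By Poincar{\'e} reducibility, the algebraic subspaces are the images of the idempotents of $\End(B)_{\Q}$. Their images under homomorphisms of abelian varieties are again algebraic.

\begin{lemma}\label{spread}
Let $\Phi:\cb \rightarrow \ca$ be a morphism of smooth and proper dg categories over $k$. There is a subring $R \subset k$, smooth over $\Z[1/2]$, and a smooth and proper model $\Phi_R:\cb_R \rightarrow \ca_R$ such that:
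\begin{itemize}
\item[(i)] the groups $HH_i$ and $HP_i$ of $\ca_R$ and $\cb_R$ over $R$, and the cokernels of $HH_i(\Phi_R)$ and $HP_i(\Phi_R)$, are finitely generated projective $R$-modules;
\item[(ii)] these modules, and the kernels of $HH_i(\Phi_R)$ and $HP_i(\Phi_R)$, commute with every base change $R \rightarrow R'$.
\end{itemize}
Any smooth and proper model over a finitely generated subring has these properties after localization. If $\cb=\perf(C)$ for a projective curve $C$, we can take $\cb_R=\perf(C_R)$ for a projective curve $C_R$.
\end{lemma}
\begin{proof}
Models of $\ca$ and $\cb$ over a finitely generated subring exist by \cite{Toen}. The perfect module defining $\Phi$ descends to a larger such subring, which becomes smooth over $\Z[1/2]$ after localization.

The complex $HH(\ca_R/R)$ is perfect and commutes with base change. After localization its homology groups are projective. Its Postnikov tower is then a finite $S^1$-equivariant filtration whose layers are shifts of finitely generated projective modules $P$ with trivial action. We have $\pi_\ast P^{tS^1}=P[u^{\pm 1}]$, with $u$ of degree $-2$. Hence $HP(\ca_R/R)$ commutes with base change and its homotopy groups are finitely generated and $2$-periodic. The same applies to $\cb_R$. Only finitely many modules now occur in (i), so they are projective after one more localization. Condition (ii) follows.
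\end{proof}

\section{From $TP$ to crystalline cohomology}\label{secTP}
In this section $p$ is an odd prime. The spectra $TC^-$, $TP$ and $HP$ are understood to be $p$-completed. For smooth and proper dg categories over a finite extension of $\Z_p$, completion does not change $HP$, whose homotopy groups are finitely generated.

\subsection{The cyclotomic Frobenius}
Let $\cd$ be a smooth and proper dg category over $\F_p$. Then $THH(\cd)$ is a perfect $THH(\F_p)$-module, so it is bounded below and its homotopy groups are finite $p$-groups. By \cite{NS} we have two natural maps
$$ can,\, \varphi: TC^-(\cd) \longrightarrow TP(\cd)\,.$$
The fiber of $can$ is $\Sigma THH(\cd)_{hS^1}$, whose homotopy groups are again finite $p$-groups. As in \cite{Weil}, we obtain an operator
$$ F_{\cd}:=\varphi\circ can^{-1}: TP_n(\cd)[1/p] \longrightarrow TP_n(\cd)[1/p]\,,$$
which commutes with all morphisms of smooth and proper dg categories over $\F_p$.

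\begin{lemma}\label{frob}
Let $C$ be a projective curve over $\F_p$, with absolute Frobenius $Fr$. On $TP_1(C)[1/p]$, the operator $F_{\perf(C)}$ is a non-zero scalar multiple of $Fr^{\ast}$.
\end{lemma}
\begin{proof}
We use the results of Bhatt, Morrow and Scholze \cite[1.12, 6.2, 8.17]{BMS}. For a quasiregular semiperfect $\F_p$-algebra $S$, the spectra $TC^-(S)$ and $TP(S)$ are even, and
$$TP_\ast(S)=\widehat{\mathbb{A}}_{crys}(S)[t^{\pm 1}]\,,$$
where $t$ is the image of a generator of $TC^-_{-2}(\F_p)$. On $\pi_0$, the map $\varphi$ is the Frobenius of $\widehat{\mathbb{A}}_{crys}(S)$, which is the map induced by the Frobenius of $S$. Moreover $\varphi(t)=ap\,t$ for some $a \in \Z_p^{\times}$, whereas $Fr^{\ast}$ fixes $t$. Therefore
$$ap\,\varphi=Fr^{\ast}\circ can$$
as maps of quasisyntomic sheaves $\pi_2TC^- \rightarrow \pi_2TP$. The cohomology of $C$ with coefficients in $\pi_{2i}TP$ is crystalline cohomology, which lies in degrees $0$, $1$ and $2$. The same is true for $\pi_{2i}TC^-$ after inverting $p$. By quasisyntomic descent, $TP_1(C)[1/p]$ and $TC^-_1(C)[1/p]$ are thus obtained from $H^1(C,\pi_2TP)$ and $H^1(C,\pi_2TC^-)$ by inverting $p$. The lemma follows.
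\end{proof}

\subsection{Comparison with a lift}
We need the following result over the prime field only.

\begin{theorem}[{Petrov--Vologodsky \cite[Theorem~1]{PV}}]\label{PVthm}
For every dg category $\cd$ over $\Z_p$ there are isomorphisms, natural in $\cd$,
$$ \theta_{\cd}: HP_n(\cd/\Z_p) \stackrel{\sim}{\longrightarrow} TP_n(\cd\otimes_{\Z_p}\F_p)\,.$$
\end{theorem}

The category $\cd$ need not be smooth or proper. We now show that this naturality suffices to relate $\theta$ to the classical crystalline structure on $H^1$. Let $\cc$ be a projective curve over $\Z_p$, with special fiber $C$. By \eqref{HKR}, we can regard $\theta_{\perf(\cc)}$ as an isomorphism $\theta_{\cc}: H^1_{dR}(\cc/\Z_p) \rightarrow TP_1(C)$.

\begin{lemma}\label{restriction}
Let $U \subset C$ be a dense affine open subscheme and $\cu$ the corresponding open subscheme of the $p$-adic completion of $\cc$. The restriction map
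$$ r: H^1_{dR}(\cc/\Z_p) \longrightarrow H^1_{dR}(\cu/\Z_p)$$
to continuous de Rham cohomology is injective.
\end{lemma}
\begin{proof}
Choose a dense affine open $U'\subset C$ containing the finite set $C \setminus U$, with formal lift $\cu'$. By formal GAGA, a class is represented by a \v{C}ech cocycle $(\omega,\omega',f)$, where $\omega$ and $\omega'$ are $1$-forms on $\cu$ and $\cu'$, and $df=\omega'-\omega$ on $\cu\cap\cu'$. If the class lies in the kernel of $r$, we can subtract a coboundary and assume that $\omega=0$. Then $df$ is regular on $\cu'$.

Let $z \in C\setminus U$. The completed local ring of $\cc$ at $z$ is $W(\kappa(z))[[x]]$. Expand $f=\sum_{n \in \Z}a_nx^n$ in the $p$-completion of $W(\kappa(z))[[x]][1/x]$. Since $df$ is regular, $na_n=0$ for $n<0$, and so $a_n=0$ for $n<0$. Thus $f$ extends to $U'$ modulo every power of $p$, and therefore to $\cu'$. The cocycle is a coboundary.
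\end{proof}

Recall from \cite{BO} that a morphism $g_0:C \rightarrow C'$ between the special fibers of smooth formal schemes induces a map $g_{0,crys}^{\ast}$ on the de Rham cohomology of these formal schemes. This map is functorial in $g_0$, and it equals $g^{\ast}$ whenever $g_0$ has a lift $g$.

\begin{proposition}\label{compare}
Let $\cc$ and $\cc'$ be projective curves over $\Z_p$, and $g_0:C \rightarrow C'$ a finite morphism of their special fibers. The following square commutes:
$$
\xymatrix{
H^1_{dR}(\cc'/\Z_p) \ar[r]^-{\theta_{\cc'}} \ar[d]_{g_{0,crys}^{\ast}} & TP_1(C') \ar[d]^{g_0^{\ast}}\\
H^1_{dR}(\cc/\Z_p) \ar[r]_-{\theta_{\cc}} & TP_1(C)\,.
}
$$
\end{proposition}
\begin{proof}
Choose a dense affine open $U' \subset C'$ and put $U=g_0^{-1}(U')$, which is dense and affine. Let $\cu=\Spf(S)$ and $\cu'=\Spf(S')$ be the corresponding formal opens, with restriction maps $r$ and $r'$. By smoothness, $g_0$ lifts to $g:\cu \rightarrow \cu'$. Apply the naturality of $\theta$ to the three $\Z_p$-linear dg functors
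$$ \perf(\cc') \rightarrow \perf(S')\,, \qquad g^{\ast}:\perf(S') \rightarrow \perf(S)\,, \qquad \perf(\cc) \rightarrow \perf(S)\,.$$
Modulo $p$, the composite of the first two is $g_0^{\ast}$ followed by the third. Hence
$$ r\circ \theta_{\cc}^{-1}\circ g_0^{\ast}\circ \theta_{\cc'}=g^{\ast}\circ r'=r \circ g_{0,crys}^{\ast}\,,$$
and we conclude by lemma~\ref{restriction}.
\end{proof}

\subsection{Kernels}
Let $\kappa$ be a finite field of characteristic $p$, and put $W=W(\kappa)$. Consider a smooth and proper dg category $\ca$ over $W$, a projective curve $\cc$ over $W$ with special fiber $C$, and a morphism $\Phi:\perf(\cc) \rightarrow \ca$. Using Berthelot's isomorphism $H^1_{dR}(\cc/W)\simeq H^1_{crys}(C/W)$, we regard the kernel of $HP_1(\Phi)[1/p]$ as a subspace
$$ V(\Phi) \subseteq H^1_{crys}(C/W)[1/p]\,.$$

\begin{proposition}\label{kernel}
The subspace $V(\Phi)$ has the following properties:
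\begin{itemize}
\item[(i)] it is stable under the (semilinear) crystalline Frobenius;
\item[(ii)] it depends only on the reduction of $(\ca,\cc,\Phi)$ modulo $p$.
\end{itemize}
\end{proposition}
\begin{proof}
Since $W$ is finite {\'e}tale over $\Z_p$, restriction of scalars to $\Z_p$ preserves smoothness and properness, and it does not change $HP$ or de Rham cohomology. By theorem~\ref{PVthm},
$$\theta_{\cc}(V(\Phi))=\ker\big(TP_1(C)[1/p] \rightarrow TP_1(\ca\otimes_W\kappa)[1/p]\big)\,.$$
The right-hand side is stable under $F_{\perf(C)}$, because the cyclotomic Frobenius is natural. By lemma~\ref{frob} it is stable under $Fr^{\ast}$. Proposition~\ref{compare}, with $g_0=Fr$, gives (i). The right-hand side also depends only on the reduction. Proposition~\ref{compare}, applied to two lifts of $C$ with $g_0$ the identity, gives (ii).
\end{proof}

\section{Algebraicity of kernels}\label{secmain}
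\begin{theorem}\label{main}
Let $\ca$ be a smooth and proper dg category over $k$, $C$ a projective curve over $k$ and $\Phi:\perf(C) \rightarrow \ca$ a morphism. The kernel of $HP_1(\Phi)$ is an algebraic subspace of $H^1_{dR}(C)=H(J(C))$.
\end{theorem}

\subsection{Proof of theorem~\ref{main}}
Choose a model $\Phi_R:\perf(C_R) \rightarrow \ca_R$ as in lemma~\ref{spread}. Put $S=\Spec(R\otimes \Q)$ and
$$\ch=H^1_{dR}(C_R/R)\,, \qquad \cv=\ker HP_1(\Phi_R) \subseteq \ch\,.$$
Then $\cv$ is a direct summand of $\ch$, and its formation commutes with base change. We may therefore assume that $k$ is the fraction field of $R$.

\begin{lemma}\label{closed}
For every closed point $s \in S$, the subspace $\cv_s \subseteq H^1_{dR}(C_s)$ is algebraic.
\end{lemma}
\begin{proof}
The residue field $K$ of $s$ is a number field. For almost all finite places $v$, the map $R \rightarrow K_v$ has values in $\co_v$, and $\co_v$ is the ring of Witt vectors of its residue field. By proposition~\ref{kernel}(i), the subspace $\cv_s\otimes_KK_v$ is stable under the crystalline Frobenius. Apply theorem~\ref{bost} to the Albanese variety $J(C_s)^{\vee}$. It shows that $\cv_s$ is the pull-back of $H^1_{dR}(X)$ for some quotient $X$ of $J(C_s)^{\vee}$. Equivalently, $\cv_s$ is the homology of the image of $X^{\vee}$ in $J(C_s)$.
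\end{proof}

\begin{lemma}\label{horizontal}
The subbundle $\cv\otimes \Q$ is stable under the Gauss--Manin connection $\nabla$ of the family of curves $C_R$.
\end{lemma}
\begin{proof}
Choose a point $x:R \rightarrow W=W(\kappa)$ with $\kappa$ finite, for instance one of those used in the previous proof. Put $L=W[1/p]$. A choice of {\'e}tale coordinates centered at $x$ gives a homomorphism $R \rightarrow W[[t_1,\ldots,t_d]]$. Its specializations at $a \in (pW)^d$ are $W$-points $x_a$ of $\Spec(R)$, all with the same reduction as $x=x_0$.

Let $w_0 \in \cv_x$, and let $w \in \ch\otimes_RL[[t_1,\ldots,t_d]]$ be the horizontal section with $w(0)=w_0$. It converges on $(pW)^d$, and $w_0 \mapsto w(a)$ is the isomorphism between the two fibers given by crystalline cohomology of the common special fiber, see \cite[\S 7]{BO}. By proposition~\ref{kernel}(ii), we have $w(a) \in \cv_{x_a}[1/p]$ for all $a$. Since $\ch/\cv$ becomes free over $W[[t_1,\ldots,t_d]]$, the image of $w$ in this quotient is a vector of power series which converge and vanish on $(pW)^d$. Hence this image is zero.

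As $w_0$ runs through a basis of $\cv_x$, the sections $w$ form a horizontal basis of $\cv\otimes_RL[[t_1,\ldots,t_d]]$. The $R$-linear map $\cv \rightarrow (\ch/\cv)\otimes_R\Omega^1_{R/\Z}$ induced by $\nabla$ therefore vanishes over $L[[t_1,\ldots,t_d]]$. Since $R$ is a smooth domain, it injects into this ring, and the lemma follows.
\end{proof}

We now finish the proof. Choose an embedding $k \subset \C$, which defines a point $\eta \in S(\C)$. The connected component $S^{\circ}$ of $S(\C)$ containing $\eta$ also contains a point $s$ defined over $\overline{\Q}$. Let $\mathbb{H}$ be the variation of rational Hodge structure on $S^{\circ}$ given by the first cohomology of the curves. It is polarized by the cup product.

By lemma~\ref{horizontal}, the bundle $\cv$ corresponds to a complex local subsystem of $\mathbb{H}\otimes \C$. By lemma~\ref{closed}, its fiber at $s$ is the complexification of a rational Hodge substructure. As $S^{\circ}$ is connected, it is the complexification of a local subsystem $\mathbb{V} \subseteq \mathbb{H}$. The polarization is non-degenerate on $\mathbb{V}_s$, and hence on every fiber of $\mathbb{V}$. The orthogonal projection onto $\mathbb{V}$ is thus a global section $e$ of the local system $\End(\mathbb{H})$, of type $(0,0)$ at $s$. By the theorem of the fixed part \cite[4.1.2]{Deligne}, it is of type $(0,0)$ at every point. Consequently $e_{\eta}$ is an idempotent of
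$$\End(J(C)_{\C})_{\Q}=\End(J(C)_{\overline{k}})_{\Q}\,.$$
It acts on $H^1_{dR}(C_{\overline{k}})$ as the orthogonal projection onto $\cv\otimes_R\overline{k}$. This projection is defined over $k$, and endomorphisms act faithfully on de Rham homology. Hence $e_{\eta}$ is Galois invariant, and so it belongs to $\End(J(C))_{\Q}$. Its image is $\cv\otimes_Rk$. This proves theorem~\ref{main}. \qed

\section{Picard varieties}
\subsection{Noncommutative motives}
We recall the setting of \cite{MT}. The category $\NChow$ is the idempotent completion of the category of smooth and proper dg categories over $k$, with morphisms $\Hom(\cb,\ca)=K_0(\cb^{op}\otimes\ca)_{\Q}$. The category $\NHom$ is the idempotent completion of its quotient by the morphisms which vanish on $HP_0$ and $HP_1$. Numerical equivalence gives in the same way a semisimple category $\NNum$. The functors $\NChow \rightarrow \NHom \rightarrow \NNum$ are full.

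Let $\Ab$ be the semisimple category of abelian varieties over $k$ up to isogeny. Each of its objects is a summand of a Jacobian. By \cite[\S4]{MT} there is a fully faithful functor
$$ h:\Ab \longrightarrow \NHom\,, \qquad HP_1(h(B))=H(B)\,, \qquad HP_0(h(B))=0\,,$$
which remains fully faithful in $\NNum$. For a projective curve $C$, the object $h(J(C))$ is a summand of $\perf(C)$, and $HP_1$ vanishes on a complement. Note that a morphism of $\NHom$ with source $h(B)$ is determined by its effect on $HP_1$.

\begin{notation}
For $N \in \NChow$, we write $HP_1^{curv}(N)$ for the sum of the images of $HP_1(\Gamma)$, over all projective curves $C$ and all $\Gamma:\perf(C) \rightarrow N$.
\end{notation}

\begin{lemma}\label{kermot}
For every morphism $f:h(B) \rightarrow N$ of $\NHom$, the kernel of $HP_1(f)$ is an algebraic subspace of $H(B)$.
\end{lemma}
\begin{proof}
Write $B$ as a summand of $J(C)$ and $N$ as a summand of a smooth and proper dg category $\ca$. The composite $\perf(C) \rightarrow h(B) \rightarrow N \rightarrow \ca$ has a non-zero multiple which is induced by a morphism $\Phi$ of dg categories. The kernel of $HP_1(f)$ is the image of $\ker HP_1(\Phi)$ under the projection $H(J(C)) \rightarrow H(B)$. Apply theorem~\ref{main}.
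\end{proof}

\subsection{Main theorem}
\begin{theorem}\label{picard}
The functor $h$ has a right adjoint $\Pic:\NHom \rightarrow \Ab$. For every $N \in \NChow$, the counit $\epsilon_N:h(\Pic(N)) \rightarrow N$ induces an isomorphism
$$ H(\Pic(N)) \stackrel{\sim}{\longrightarrow} HP_1^{curv}(N)\,.$$
There is a natural epimorphism from $\Pic(N)$ to the Jacobian $\mathbf{J}(N)$ of \cite{MT}. It is invertible if and only if homological and numerical equivalence agree on $\Hom(h(B),N)$ for all $B$.
\end{theorem}
\begin{proof}
Let $N \in \NHom$. Call a morphism $f:h(B) \rightarrow N$ {\em reduced} if $HP_1(f)$ is injective. In that case $2\dim B \leq \dim HP_1(N)$, so we can choose a reduced morphism $\epsilon:h(P) \rightarrow N$ with $\dim P$ maximal. We claim that
\begin{equation}\label{adj}
\Hom_{\Ab}(B,P) \longrightarrow \Hom_{\NHom}(h(B),N)\,, \qquad u \mapsto \epsilon\circ h(u)\,,
\end{equation}
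is bijective for all $B$. It is injective because $H$ is faithful and $\epsilon$ is reduced.

Let $g:h(B) \rightarrow N$ be any morphism. By lemma~\ref{kermot}, the kernel of $HP_1$ of the morphism $(\epsilon,g):h(P\oplus B) \rightarrow N$ is $H(B_0)$ for a subobject $B_0$ of $P\oplus B$. Let $\pi:P\oplus B \rightarrow Q$ be the quotient by $B_0$. Using a section of $\pi$, we can write $(\epsilon,g)=\epsilon'\circ h(\pi)$ with $\epsilon'$ reduced. The restriction $\pi|_P$ is injective on homology, since $\epsilon$ is reduced. By maximality of $\dim P$, it is an isomorphism. Hence $g=\epsilon\circ h((\pi|_P)^{-1}\circ \pi|_B)$, which proves the claim. We put $\Pic(N)=P$ and $\epsilon_N=\epsilon$.

The restriction to $h(J(C))$ of any morphism $\perf(C) \rightarrow N$ factors through $\epsilon$. Thus $HP_1^{curv}(N)$ is contained in the image of $HP_1(\epsilon)$. The reverse inclusion holds because $P$ is a summand of a Jacobian.

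Finally, $\mathbf{J}(N)$ is by definition the sum of those simple summands of $N \in \NNum$ which come from $\Ab$. So $\Hom_{\Ab}(B,\mathbf{J}(N))=\Hom_{\NNum}(h(B),N)$. By fullness and \eqref{adj}, we obtain surjections $\Hom_{\Ab}(B,\Pic(N)) \rightarrow \Hom_{\Ab}(B,\mathbf{J}(N))$, natural in $B$ and $N$. The last two assertions follow from the Yoneda lemma.
\end{proof}

\begin{remark}
As a right adjoint, $\Pic$ is additive. If $\ca$ has a semi-orthogonal decomposition with components $\ca_1$ and $\ca_2$, then $\ca\simeq\ca_1\oplus\ca_2$ in $\NChow$, and so $\Pic(\ca)\simeq \Pic(\ca_1)\times\Pic(\ca_2)$.
\end{remark}

\begin{example}
Let $X$ be a smooth projective complex variety. Let $N^{2i+1}$ be the Hodge substructure of $H^{2i+1}(X,\Q)$ generated by the images of the first cohomology of curves under algebraic correspondences. Up to twist, it is the first homology of the algebraic intermediate Jacobian $J^a_i(X)$, see \cite{Vial}. It is a quotient of $H^1(C,\Q)$ for a single, possibly disconnected, curve $C$. Polarizable Hodge structures are semisimple, and Hodge morphisms between the first cohomology groups of curves are algebraic. So every Hodge morphism from the first homology of an abelian variety $B$ to the twist of $N^{2i+1}$ is algebraic. By the comparison with Chow motives in \cite[\S3]{MT}, it follows that
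$$\Hom_{\NHom}(h(B),\perf(X))=\bigoplus_i\Hom_{\Ab}(B,J_i^a(X))\,.$$
Hence $\Pic(\perf(X))\simeq\prod_iJ_i^a(X)$. The corresponding statement for $\mathbf{J}$ in \cite[1.7]{MT} assumes that certain intersection pairings are non-degenerate.
\end{example}

\section{Hochschild homology and the Picard variety}
In this section we identify the Lie algebra of $\Pic(\ca)$ with a subspace of $HH_{-1}(\ca)$. The following proposition is Mathew's proof \cite{Mathew} of Kaledin's degeneration theorem, carried out for a morphism instead of an object.

\begin{proposition}\label{strict}
For every morphism $\Phi:\cb \rightarrow \ca$ of smooth and proper dg categories over $k$, we have
$$ \rk HP_1(\Phi)=\sum_{i \text{ odd}}\rk HH_i(\Phi)\,.$$
\end{proposition}
\begin{proof}
By lemma~\ref{spread}, we can specialize to a number field without changing the ranks. Restriction of scalars multiplies all of them by the same degree, so we may assume that $k=\Q$. The ring spectrum $\Q$ is the filtered colimit of the localizations $\mathbb{S}[1/m]$ of the sphere. Smooth and proper categories and their morphisms descend along filtered colimits of commutative ring spectra \cite[\S3]{Mathew}. Hence $\Phi$ comes from a morphism of smooth and proper $\mathbb{S}[1/m]$-linear categories. Enlarge $m$ so that the induced model over $\Z[1/m]$ satisfies the conclusions of lemma~\ref{spread}, and choose a prime $p\nmid m$. It suffices to prove the formula for the reduction modulo $p$.

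Let $\widetilde{\cd}$ be a smooth and proper $\mathbb{S}[1/m]$-linear category, and $\cd=\widetilde{\cd}\otimes\F_p$. We have
$$THH(\cd)\simeq THH(\widetilde{\cd})\otimes THH(\F_p)\,, \qquad HH(\cd/\F_p)\simeq THH(\widetilde{\cd})\otimes \F_p\,.$$
After forgetting the circle action, $THH(\F_p)$ is an $\F_p$-algebra. By B{\"o}kstedt's theorem its homotopy ring is $\F_p[\sigma]$, with $\sigma$ of degree $2$. We obtain an isomorphism
$$ THH_\ast(\cd)\simeq HH_\ast(\cd/\F_p)\otimes_{\F_p}\F_p[\sigma]\,,$$
natural in $\widetilde{\cd}$. On the other hand, as $\cd$ is smooth and proper, the cyclotomic Frobenius induces a natural equivalence
$$THH(\cd)[\sigma^{-1}]\simeq THH(\cd)^{tC_p}\simeq HP(\cd/\F_p)\,,$$
see \cite[\S4]{Mathew} and \cite[3.4]{AMN}. Therefore $HP_1(\cd/\F_p)\simeq\bigoplus_{i \text{ odd}}HH_i(\cd/\F_p)$, naturally in $\widetilde{\cd}$, and the formula follows.
\end{proof}

For a projective curve $C$, the odd Hochschild homology consists of
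$$HH_{-1}(C)=H^1(C,\co)=\Lie J(C)\,, \qquad HH_1(C)=H^0(C,\Omega^1)=(\Lie J(C)^{\vee})^{\ast}\,.$$
A correspondence between curves acts on these spaces through the associated homomorphism of Jacobians.

\begin{theorem}\label{hodge}
Let $\ca$ be a smooth and proper dg category over $k$. The counit $\epsilon_{\ca}$ induces natural injections
$$ \Lie\Pic(\ca) \hookrightarrow HH_{-1}(\ca)\,, \qquad (\Lie \Pic(\ca)^{\vee})^{\ast} \hookrightarrow HH_1(\ca)\,.$$
Their images are the subspaces generated by projective curves.
\end{theorem}
\begin{proof}
By proposition~\ref{strict}, a morphism of $\NChow$ between smooth and proper dg categories which vanishes on $HP_1$ also vanishes on $HH_i$ for all odd $i$. Thus the functors $HH_i$, for $i$ odd, are defined on $\NHom$, and $\epsilon_{\ca}$ induces maps as in the statement. Write $\Pic(\ca)$ as a summand of $J(C)$, and let $\Phi:\perf(C) \rightarrow \ca$ represent a non-zero multiple of the projection followed by $\epsilon_{\ca}$. By theorem~\ref{picard}, the rank of $HP_1(\Phi)$ is $2\dim\Pic(\ca)$. By proposition~\ref{strict}, this is the sum of the ranks of our two maps. Each of them has a source of dimension $\dim\Pic(\ca)$, so both are injective. The description of the images follows from the universal property of $\epsilon_{\ca}$.
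\end{proof}

\begin{corollary}
We have
$$\dim HP_1^{curv}(\ca)=2\dim\Pic(\ca)\leq 2\min\{\dim HH_{1}(\ca),\dim HH_{-1}(\ca)\}\,.$$
Up to isogeny, only finitely many simple abelian varieties $B$ admit a non-zero morphism $h(B) \rightarrow \ca$ in $\NHom$, namely the simple factors of $\Pic(\ca)$.
\end{corollary}

\section{From topological $K$-theory to $HP$}
In this section $k=\C$. By \cite[Theorem~1.1]{Blanc}, the Chern character $Ch^{top}$ is a natural transformation of Morita invariant functors. For a smooth variety $X$, it identifies with the usual Chern character on the topological $K$-theory of $X(\C)$.

\begin{definition}
Let $K_1^{curv}(\ca)\subseteq K_1^{top}(\ca)$ be the subgroup generated by the images of $K_1^{top}(\Phi)$, over all projective curves $C$ and all morphisms $\Phi:\perf(C) \rightarrow \ca$. We denote by $\Lambda(\ca)\subseteq HP_1(\ca)$ the $\Q$-span of $Ch^{top}(K_1^{curv}(\ca))$.
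\end{definition}

\begin{theorem}\label{lattice}
For every smooth and proper dg category $\ca$ over $\C$, there is a natural isomorphism $\Lambda(\ca)\simeq H_1(\Pic(\ca),\Q)$. The inclusion of $\Lambda(\ca)$ in $HP_1(\ca)$ induces an isomorphism
$$ \Lambda(\ca)\otimes_{\Q}\C \stackrel{\sim}{\longrightarrow} HP_1^{curv}(\ca)\,.$$
\end{theorem}
\begin{proof}
For a projective curve $C$, the Chern character maps $K_1^{top}(\perf(C))_{\Q}$ onto the subspace $\lambda\cdot H_1(J(C),\Q)$ of $H(J(C))$. Here $\lambda \in \C^{\times}$ is a normalization constant, independent of $C$. Let $P=\Pic(\ca)$, and let $\iota:H(P) \rightarrow HP_1(\ca)$ be the injection induced by $\epsilon_{\ca}$.

By theorem~\ref{picard}, for each $\Phi:\perf(C) \rightarrow \ca$ we have $HP_1(\Phi)=\iota\circ H(u)$ for some $u \in \Hom_{\Ab}(J(C),P)$. The map $H(u)$ preserves rational homology. By naturality of $Ch^{top}$, it follows that
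$$ \Lambda(\ca)\subseteq \lambda\cdot\iota(H_1(P,\Q))\,.$$
For suitable $C$ and $\Phi$ the homomorphism $u$ is surjective, so equality holds. Since $H_1(P,\Q)\otimes\C=H(P)$, and $\iota$ is injective with image $HP_1^{curv}(\ca)$, the theorem is proved.
\end{proof}

\appendix
\section{Frobenius-stable subspaces}\label{appendix}
Let $X$ be an abelian variety over a number field $K$. We write $H^1(X)=H^1_{dR}(X/K)$, and $\Fil(X)\subseteq H^1(X)$ for the invariant differentials. At a finite place $v$ of good reduction, unramified over an odd prime $p$, the space $H^1(X)\otimes_KK_v$ carries the semilinear and bijective crystalline Frobenius $F_v$.

\begin{definition}
A $K$-subspace $V\subseteq H^1(X)$ is {\em Frobenius-stable} if $V\otimes_KK_v$ is stable under $F_v$ for all but finitely many $v$.
\end{definition}

\begin{theorem}\label{bost}
Every Frobenius-stable subspace of $H^1(X)$ is the pull-back of $H^1(Y)$ for a quotient abelian variety $Y$ of $X$.
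\end{theorem}

The method is the one used for the Ogus realization of abelian varieties in \cite[7.4]{Andre}, \cite{ABB} and \cite{Tang}. We include a proof because we need a statement about subobjects rather than morphisms. The main input is the following.

\begin{theorem}[{Bost \cite[2.3]{Bost}}]\label{bost0}
Let $G$ be an algebraic group over a number field and $\mathfrak{h}$ a Lie subalgebra of $\Lie G$. If the reduction of $\mathfrak{h}$ at almost every finite place is closed under $p$-th powers, then $\mathfrak{h}$ is the Lie algebra of an algebraic subgroup of $G$.
\end{theorem}

For a quotient $Y$ of $X$, we regard $H^1(Y)$ as a subspace of $H^1(X)$. Note that $\Fil(Y)=H^1(Y)\cap\Fil(X)$.

\begin{lemma}\label{sandwich}
If $V \subseteq H^1(X)$ is Frobenius-stable, there is a quotient $Y$ of $X$ such that $\Fil(Y)\subseteq V \subseteq H^1(Y)$.
\end{lemma}
\begin{proof}
Let $E(X)$ be the universal vector extension of $X$. By \cite{MM}, its Lie algebra is the dual of $H^1(X)$, and the Lie algebra of its vector part is the annihilator $\Fil(X)^{\perp}$. This holds over any base and is functorial in $X$.

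In characteristic $p$, the $p$-th power operation on the Lie algebra of a smooth commutative group is given by the differential of its Verschiebung. The Verschiebung of $E(X_v)$ is the map induced by the Verschiebung of the reduction $X_v$. Indeed, both maps cover the latter and both vanish on the vector part, so they agree by the universal property. Hence the $p$-th power operation on $\Lie E(X_v)$ is the transpose of the reduction of $pF_v^{-1}$.

For almost all $v$, the operator $pF_v^{-1}$ preserves both $V\otimes K_v$ and the integral de Rham cohomology of $X$. It therefore preserves their intersection, which is a saturated lattice. So the reduction of $\mathfrak{h}=V^{\perp}$ is closed under $p$-th powers. By theorem~\ref{bost0}, we have $\mathfrak{h}=\Lie G$ for a connected subgroup $G\subseteq E(X)$.

Let $B$ be the image of $G$ in $X$, and put $Y=X/B$. The group $G$ is an extension of $B$ by a vector group. By the universal property of $E(B)$, the canonical map $E(B) \rightarrow E(X)$ factors through $G$. Consequently
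$$ \Lie E(B)\subseteq \mathfrak{h}\subseteq \Lie E(B)+\Fil(X)^{\perp}\,.$$
The annihilator of $\Lie E(B)$ is $H^1(Y)$. Taking annihilators gives the lemma.
\end{proof}

Reduction modulo $p$ cannot distinguish $\Fil(Y)$ from a Frobenius-stable subspace, because $F_v$ annihilates its reduction. The next lemma uses the full $p$-adic hypothesis.

\begin{lemma}\label{canonical}
If $\Fil(X)$ is Frobenius-stable, then $X=0$.
\end{lemma}
\begin{proof}
Suppose that $g=\dim X>0$, and choose a place $v$ at which $\Fil(X)$ is stable. Let $M$ be the de Rham cohomology $H^1$ of the abelian scheme over $\co_v$ extending $X$, and let $M^1\subset M$ be its Hodge filtration. We always have $F_v(M^1)\subseteq pM$. Since $M^1$ is saturated and stable, $F_v(M^1)\subseteq pM^1$. The slopes of $M$ lie in $[0,1]$ and their sum is $g$. So $M^1[1/p]$ is exactly the part of slope one, and every endomorphism of $X_v$ preserves it.

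By Grothendieck--Messing theory \cite[3.15]{BO2}, every element of $\End(X_v)_{\Q}$ then lifts to $\End(X_{K_v})_{\Q}$. By Tate's theorem \cite{Tate}, the algebra $\End(X_v)_{\Q}$ contains a commutative semisimple subalgebra of dimension $2g$. Hence $X_{\overline{K}}$ has complex multiplication.

The hypothesis passes to finite extensions of $K$ and to isogeny factors of $X$. We may thus assume that a CM field $E$ of degree $2\dim X$ acts on $X$ up to isogeny, that $K$ is Galois over $\Q$, and that $K$ contains all conjugates of $E$. Then $H^1(X)$ is the sum of the eigenlines $H_{\tau}$, indexed by the embeddings $\tau:E \rightarrow K$, and $\Fil(X)=\bigoplus_{\tau \in T}H_{\tau}$ for a CM type $T$.

Let $c \in \mathrm{Gal}(K/\Q)$ be a complex conjugation, so that $cT\cap T=\emptyset$. By Chebotarev's theorem, infinitely many places $v$ have Frobenius element $c$. At almost all of them, $F_v$ is $c$-semilinear and commutes with $E$. It therefore maps $H_{\tau}\otimes K_v$ onto $H_{c\tau}\otimes K_v$, and it does not preserve $\Fil(X)\otimes K_v$. This is a contradiction.
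\end{proof}

\begin{proof}[Proof of theorem~\ref{bost}]
First, a Frobenius-stable subspace $V'$ contained in $\Fil(X)$ is zero. Indeed, lemma~\ref{sandwich} gives a quotient $Y'$ with
$$\Fil(Y')\subseteq V'\subseteq H^1(Y')\cap\Fil(X)=\Fil(Y')\,,$$
and lemma~\ref{canonical} shows that $Y'=0$.

Now let $V$ be any Frobenius-stable subspace, and choose $Y$ as in lemma~\ref{sandwich}. A polarization of $Y$ gives a perfect alternating pairing on $H^1(Y)$. The subspace $\Fil(Y)$ is its own orthogonal, and $\langle F_vx,F_vy\rangle=p\,\sigma_v\langle x,y\rangle$, where $\sigma_v$ is the Frobenius of $K_v$. The orthogonal of $V$ in $H^1(Y)$ is therefore Frobenius-stable and contained in $\Fil(Y)$. By the first paragraph it is zero, and so $V=H^1(Y)$.
\end{proof}

\end{document}
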